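\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coh}{Coh}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{On the Extension of Local Stability Conditions to Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to S$ be a contraction of a smooth complex projective variety that is an isomorphism outside finitely many points of $S$. We prove that every normalized stability condition on the category supported on the exceptional fibres that deforms to large volume extends to $\Db(X)$. The extension of its central charge can be prescribed arbitrarily, provided that the volume of $S$ is then made large. In particular, the mirror family of the local projective plane lifts to the stability manifold of any projective threefold in which such a plane is contracted. The main step is an estimate showing that, at large volume, the support constant of a stability condition is controlled by the objects on the exceptional fibres.
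\end{abstract}

\maketitle

\section{Introduction}

The space $\Stab(X)$ of stability conditions on the derived category of a smooth projective variety $X$ was introduced by Bridgeland \cite{B2}. It is expected to enlarge the complexified ample cone, and to continue it past the faces along which subvarieties of $X$ are contracted.

For a long time no stability conditions were known on most varieties of dimension three or more. The expected picture was therefore studied in local models, where $\Db(X)$ is replaced by the category of objects supported on the contracted locus. This was done for threefold flops by Bridgeland \cite{B3}, Toda \cite{T1} and Hirano--Wemyss \cite{HW}, and for the local projective plane by Bridgeland \cite{B4} and Bayer--Macr\`i \cite{BM}. The resulting manifolds have the walls, conifold points and monodromy predicted by mirror symmetry. These works leave open whether a local stability manifold actually occurs inside $\Stab(X)$, that is, whether its points extend to the whole derived category.

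Recently Li \cite{Li} constructed stability conditions of large volume on every smooth projective variety. By \cite{LLL} and \cite{C}, they satisfy the support property for the full numerical Grothendieck group and determine a canonical connected component $\Stab^\dagger(X)$. In this construction all subvarieties of $X$ are large, whereas the local models describe what happens when some of them shrink.

The extension problem has been approached one geometry at a time. Toda \cite{T2} crossed the wall given by a $(-1)$-curve on a surface, and gave a conjectural construction for extremal contractions of threefolds. Blow-ups of surfaces were studied further by Karube \cite{Ka}. The work closest to ours is \cite{HR}, where continuous families of stability conditions on projective small resolutions of nodal threefolds are obtained by gluing slicings; see also \cite{Ch}.

In this article we solve the extension problem, in every dimension, for all contractions whose exceptional locus has finite image. Nothing is assumed about the exceptional fibres or the singularities of the target, and no description of the local stability conditions is needed.

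\subsection{Local stability conditions}
Let $f\colon X\to S$ be a birational morphism from a smooth complex projective variety to a projective variety. Assume that $f$ is an isomorphism over the complement of a nonempty finite set $\Sigma\subset S$, and put $E=f^{-1}(\Sigma)$. Let $L$ be the pullback of a very ample line bundle on $S$. We denote by $\Lambda$ the numerical Grothendieck ring of $X$, and set $\ell=\log[L]\in\Lambda\otimes\mathbb{Q}$.

Let $\cD_\Sigma\subset\Db(X)$ be the subcategory of objects supported on $E$. We consider stability conditions on $\cD_\Sigma$ with respect to the image of $K_0(\cD_\Sigma)$ in $\Lambda$. Those that are \textbf{normalized}, in the sense that $Z(\cO_x)=-1$, form a complex manifold $\Stab(X/S)$.

Stability conditions on $X$ of sufficiently large volume restrict to $\cD_\Sigma$; see Lemma \ref{start} for the precise meaning. We denote by
\[
\Stab^\dagger(X/S)\subset\Stab(X/S)
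\]
the union of the connected components that contain these restrictions.

\subsection{The main result}
We write $d(\sigma,\sigma')$ for the distance between the slicings of two stability conditions.

\begin{theorem}\label{main}
Let $\tau\in\Stab^\dagger(X/S)$, and let $Z\colon\Lambda\to\CC$ be any homomorphism extending the central charge of $\tau$. For all $t\gg0$ there is a unique $\sigma=\sigma(\tau,Z,t)\in\Stab(X)$ such that
\begin{enumerate}
\item the central charge of $\sigma$ is $Z^t(G)=Z(e^{-it\ell}\cdot[G])$;
\item $d(\sigma,\sigma\otimes L)<1$;
\item an object of $\cD_\Sigma$ is $\sigma$-\textup(semi\textup)stable of phase $\phi$ if and only if it is $\tau$-\textup(semi\textup)stable of phase $\phi$, and $\cO_x$ is $\sigma$-stable of phase $1$ for $x\notin E$.
\end{enumerate}
It belongs to $\Stab^\dagger(X)$. The lower bound on $t$ is locally uniform in $(\tau,Z)$, and $\sigma(\tau,Z,t)$ is continuous in $(\tau,Z,t)$ and holomorphic in $(\tau,Z)$.
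\end{theorem}

\begin{corollary}\label{embedding}
There is a continuous embedding $\Stab^\dagger(X/S)\hookrightarrow\Stab^\dagger(X)$ with left inverse given by restriction to $\cD_\Sigma$. On any relatively compact open subset it can be chosen holomorphic.
\end{corollary}

Uniqueness makes the extension compatible with derived equivalences over $S$, see Corollary \ref{equivalence}. For the two local models mentioned above we obtain the following.

\begin{corollary}\label{plane}
Suppose that $\dim X=3$ and that $E\simeq\PP^2$ has normal bundle $\cO(-3)$. Then the Bayer--Macr\`i family of stability conditions on $\cD_\Sigma$, whose central charges solve the Picard--Fuchs equation of the mirror of local $\PP^2$, extends to a continuous family in $\Stab^\dagger(X)$. The spherical twists in the sheaves $\cO_E(k)$ preserve $\Stab^\dagger(X)$.
\end{corollary}

\begin{corollary}\label{flop}
The derived equivalence associated with a flop $X\dashrightarrow X^+$ of smooth projective threefolds, of relative Picard number one, identifies $\Stab^\dagger(X)$ with $\Stab^\dagger(X^+)$.
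\end{corollary}

Here is an outline of the proof. We join $\tau$ by a path to a local stability condition that is known to extend, and try to lift this path to $\Stab(X)$. The lift exists as long as the logarithmic derivative of the central charge stays bounded on stable objects.

The key point is Proposition \ref{localization}: when $S$ is large, this bound can be tested on $\cD_\Sigma$. Indeed, tensoring with $L$ is then almost exact, so a section $s$ of a power of $L$ acts on a stable object almost as an endomorphism. As in Fitting's lemma, the object splits into a part killed by a power of $s$ and a part on which $s$ is almost invertible. For a suitable $s$ the second part hardly feels the deformation. Noetherian induction then moves any offending object to $E$.

The finiteness of $\Sigma$ is used in this step, and we prove no existence statement for contractions with positive-dimensional centres. The bound on $t$ is not effective.

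\subsection{Organization of the paper}
Section \ref{prelim} contains background on masses and deformations. In Section \ref{adapted} we prove uniqueness, for an arbitrary morphism to a projective variety. In Section \ref{volume} we show that the volume of the base can be increased indefinitely, with uniform estimates. The localization estimate is proved in Section \ref{local} and Theorem \ref{main} in Section \ref{existence}. Section \ref{threefolds} treats threefolds. In Appendix \ref{appendix} we check the properties of Li's stability conditions that we need.

\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}
We work over $\CC$, all functors are derived, and $n=\dim X\ge1$.

For $\xi\in\Hom(\Lambda,\CC)$ and $\beta\in\Lambda_\CC$ we write $\xi\beta$ for the functional $\gamma\mapsto\xi(\beta\gamma)$. The pairing $\chi(\beta\gamma)$ on $\Lambda_\CC$ is nondegenerate, and $\beta^{n+1}=0$ if $\beta$ has rank zero. So a normalized functional $Z$ has the form $-\chi a$, where $a$ is a unit of rank one. Consequently every functional is uniquely of the form $Z\beta$, and it vanishes on $[\cO_x]$ exactly when $\beta$ has rank zero.

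In Sections \ref{adapted} and \ref{volume}, $f\colon X\to S\subset\PP(V^\vee)$ is an arbitrary morphism to an embedded projective variety. We put $L=f^*\cO(1)$ and $G(k)=G\otimes L^k$. A form $s\in\mathrm{Sym}^kV$ \textbf{kills} an object $G$ if the morphism $s\colon G\to G(k)$ is zero. In this case $G$ is supported on $\{s=0\}$, and $s$ kills $G\otimes F$ for every $F$. We denote by
\[
K_s=[L^{-k}\xrightarrow{\,s\,}\cO]
\]
the Koszul complex in degrees $-1$ and $0$. It is killed by $s$.

For a finite set $\Sigma\subset S$, the category of objects supported on $f^{-1}(\Sigma)$ is denoted by $\cD_\Sigma$, or by $\cD_p$ if $\Sigma=\{p\}$. For $G\in\cD_\Sigma$ we have $G(1)\simeq G$, hence $\ell\cdot[G]=0$.

\subsection{Stability conditions and masses}
Stability conditions $\sigma=(Z,\cP)$ are assumed to satisfy the support property, and $\Stab(X)$ is taken with respect to $\Lambda$. We write $\phi^\pm(G)$ for the extreme phases of $G$, and $G_{>a}\to G\to G_{\le a}$ for its truncation triangle. The \textbf{stable factors} of $G$ are the Jordan--H\"older factors $G_j$ of its Harder--Narasimhan factors, and its \textbf{mass} is $m(G)=\sum|Z(G_j)|$. We put
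\[
\|\xi\|_\sigma=\sup_{G\ne0}\frac{|\xi(G)|}{m(G)},\qquad
d(\sigma,\sigma')=\sup_{G\ne0}\,\max_\pm|\phi^\pm_\sigma(G)-\phi^\pm_{\sigma'}(G)|.
\]
The first supremum may be taken over stable objects, and the support property says that it is finite for all $\xi$. The stability condition $\sigma\otimes L$ has slicing $\cP\otimes L$ and central charge $Ze^{-\ell}$.

We use the following standard facts.
\begin{itemize}
\item The map $\sigma\mapsto Z$ is a local homeomorphism, and the ball $\|Z'-Z\|_\sigma<1/4$ lifts to a neighbourhood of $\sigma$. The functions $\phi^\pm(G)$ and $\log m(G)$ are continuous, uniformly in $G$. See \cite[Theorem 7.1, Proposition 8.1]{B2} and \cite{Ba}.
\item Stability of an object is an open condition \cite[Proposition 3.3]{BM}.
\item If $\sigma$ and $\sigma'$ have the same central charge and $d(\sigma,\sigma')<1$, then $\sigma=\sigma'$ \cite[Lemma 6.4]{B2}.
\item The mass is subadditive in distinguished triangles \cite[Proposition 3.3]{I}.
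\end{itemize}

If $\sigma_u$ is a continuous lift of a smooth path $Z_u$ of central charges, we call $\|\dot Z_u\|_{\sigma_u}$ its \textbf{speed}. It is a continuous function of $u$.

\begin{lemma}\label{paths}
\begin{enumerate}
\item For $G\ne0$ the function $\log m(G)$ is plurisubharmonic. If $G_j$ are the $\sigma_u$-stable factors of $G$, then
\[
\frac{d}{du}m_u(G)=\sum_j|Z_u(G_j)|\,\mathrm{Re}\,\frac{\dot Z_u(G_j)}{Z_u(G_j)}.
\]
\item If a lift on $[u_0,u_1)$ has speed at most $c$, then $\log m_u(G)$ is $c$-Lipschitz and $\phi_u^\pm(G)$ is $(c/\pi)$-Lipschitz. If $Z_u$ extends to $u_1$, so does the lift.
\item Let $Z_u$, $0\le u\le1$, start at the central charge of $\sigma$, and let $\|\dot Z_u\|_\sigma\le c\le1/8$. Then $Z_u$ has a lift from $\sigma$ of speed at most $3c/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_i$ be the Harder--Narasimhan factors of $G$ for $\sigma$, and $G_j$ its stable factors. For $\sigma'$ near $\sigma$, the phases of the different $A_i$ remain separated and the $G_j$ remain stable. Hence
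\[
\sum|Z'(A_i)|\le m_{\sigma'}(G)\le\sum|Z'(G_j)|.
\]
The outer terms agree to first order at $\sigma$, and the logarithm of the left one is plurisubharmonic. This proves (1) and the mass estimate in (2).

In the same way, $\phi^+_{\sigma'}(G)$ lies between the phase of $Z'(A_1)$ and the largest phase of the $G_j$. This gives the estimate for $\phi^+$, and $\phi^-$ is similar. By the mass estimate, the norms $\|\cdot\|_{\sigma_u}$ are uniformly equivalent. So for $u$ near $u_1$ the rest of the path lies in the ball of radius $1/4$ around $Z_u$, and the lift extends.

In (3), as long as all masses are within a factor $3/2$ of their initial values, the speed is at most $3c/2$. By (2) they are then within a factor $e^{3/16}<3/2$, so the lift continues to $u=1$.
\end{proof}

For $A\in\Db(X)$ we set
\[
\delta_A(\sigma)=\sup_{G\ne0}\frac{m(G\otimes A)}{m(G)},
\]
and we call $\sigma$ \textbf{bounded} if all $\delta_A(\sigma)$ are finite. If $\beta=\sum c_i[A_i]$, then
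\begin{equation}\label{mult}
\|\xi\beta\|_\sigma\le\|\xi\|_\sigma\sum|c_i|\,\delta_{A_i}(\sigma).
\end{equation}

\section{Adapted stability conditions}\label{adapted}

\begin{definition}
A stability condition $\sigma\in\Stab(X)$ is \textbf{adapted} to $L$ if $d(\sigma,\sigma\otimes L)<1$.
\end{definition}

This is an open condition. It is a variant of Li's restriction property, and the conclusion of the next lemma is the Bayer property of \cite{Li}.

\subsection{Restriction to fibres}

\begin{lemma}\label{bayer}
If $\sigma$ is adapted, then $\phi^\pm(G(-1))\le\phi^\pm(G)$ for all $G\ne0$.
\end{lemma}

\begin{proof}
The Koszul complex of $V$ is exact, so $G$ is an iterated extension of objects $G(-j)[j-1]$ with $j\ge1$. Since $\sigma$ is adapted, $\phi^-(G(-j)[j-1])\ge\phi^-(G(-1))$. This proves the claim for $\phi^-$, which says that $\cP(\ge a)\otimes L\subset\cP(\ge a)$ for all $a$. Taking right orthogonals gives the claim for $\phi^+$.
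\end{proof}

\begin{lemma}\label{kill}
Let $s$ be a form of degree $k$ with $k\cdot d(\sigma,\sigma\otimes L)<1$. If $s$ kills $G$, then it kills the truncations and the stable factors of $G$.
\end{lemma}

\begin{proof}
It is enough to consider a triangle $A\to G\to B$ with $\phi^-(A)\ge\phi^+(B)$. As $s$ kills $G$, the map $s\colon A\to A(k)$ factors through $B(k)[-1]$, and the map $s\colon B\to B(k)$ factors through $A[1]$. Both vanish, because $\Hom(A[1],B(k))=0$ by comparison of phases.
\end{proof}

\begin{lemma}\label{restrict}
Let $\sigma$ be adapted and let $\Sigma\subset S$ be finite. Then $\cD_\Sigma$ is closed under truncations, so that $\sigma$ restricts to a stability condition $\sigma|_\Sigma$ on $\cD_\Sigma$. Every $\sigma|_\Sigma$-stable object is $\sigma$-stable.
\end{lemma}

\begin{proof}
Let $G\in\cD_\Sigma$ and $A=G_{>a}$. Given $p\notin\Sigma$, choose $s\in V$ that vanishes at $p$ and at no point of $\Sigma$. Then $s\colon G\to G(1)$ is an isomorphism.

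By Lemma \ref{bayer} we have $A(1)\in\cP(>a)$. So the composition $A(1)\to G(1)\xrightarrow{s^{-1}}G$ factors through a map $r\colon A(1)\to A$. Since $\Hom(A,G_{\le a}[-1])=0$, we get $r\circ s=\mathrm{id}_A$.

Thus the cone $A(1)\otimes K_s$ of $s$ is a direct summand of $A(1)$. It is killed by $s$, while $s\colon A(1)\to A(2)$ is a split monomorphism. Hence it is zero, and the support of $A$ misses $f^{-1}(p)$.

Now let $G$ be $\sigma|_\Sigma$-stable. Its endomorphisms are scalars, so it is supported over a single point $p$. Let $s_0,s\in V$ with $s_0(p)\ne0$ and $s(p)=0$. Then $s_0^{-1}s$ is a noninvertible endomorphism of $G$, so $s$ kills $G$. By Lemma \ref{kill} the $\sigma$-stable factors of $G$ lie in $\cD_p$. Therefore there is only one.
\end{proof}

The restriction $\sigma|_\Sigma$ depends continuously on $\sigma$. We will often use the following consequence: along a path of adapted stability conditions, $\sigma|_\Sigma$ is determined by its initial value and the restricted central charges.

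\subsection{Uniqueness}

\begin{proposition}\label{unique}
Let $\sigma$ and $\sigma'$ be adapted and have the same central charge. If they have the same restriction to $\cD_p$ for every closed point $p\in S$, then $\sigma=\sigma'$.
\end{proposition}

\begin{proof}
For a subspace $W\subset V$, let $\cN_W$ be the class of objects killed by all $s\in W$. By Lemma \ref{kill} it is closed under the truncations of both $\sigma$ and $\sigma'$. We prove by descending induction on $\dim W$ that $\phi^+_\sigma=\phi^+_{\sigma'}$ on $\cN_W$. For $W=V$ there are no nonzero objects, and the case $W=0$ is the proposition. So let $W\ne V$, and pick $s\in V\setminus W$.

We first show that
\begin{equation}\label{one}
\phi^+_{\sigma'}(G)\le\phi^+_\sigma(G)+1\qquad\text{for }0\ne G\in\cN_W.
\end{equation}
Put $\phi=\phi_\sigma^+(G)$, and let $B$ be $\sigma'$-semistable of phase $\psi>\phi+1$. We need $\Hom(B,G)=0$.

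For $k\ge0$ the object $G(-k)\otimes K_s$ lies in $\cN_{W+\CC s}$. Its $\sigma$-phases are at most $\phi+1$ by Lemma \ref{bayer}, and by induction so are its $\sigma'$-phases. Hence all the maps
\[
s\colon\Hom(B,G(-k-1))\longrightarrow\Hom(B,G(-k))
\]
are surjective. Consider
\[
M=f_*\mathcal{H}om(G,B\otimes\omega_X[n])\in\Db(S).
\]
By Serre duality $\mathrm H^0(S,M(k))=\Hom(B,G(-k))^\vee$. Therefore $\Hom(B,G)^\vee$ embeds into
\[
\varinjlim_k\mathrm H^0(S,M(k))=\Gamma(U,\cH^0(M)),
\]
where $U=\{s\ne0\}\subset S$ is affine.

It remains to see that $\cH^0(M)=0$. Let $\cH^i(M)$ be the top nonzero cohomology sheaf, and let $p$ be a point of its support. Let $K$ be the Koszul complex, in degrees $-r,\dots,0$, of a basis of the linear forms vanishing at $p$. Then $M\otimes K$ is supported at $p$, and $\mathrm H^i(S,M\otimes K)\ne0$ by Nakayama's lemma. By Serre duality,
\[
\Hom(B[i],G\otimes f^*K^\vee)\ne0.
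\]
The target lies in $\cD_p$, where tensoring with $L$ changes nothing, so it is isomorphic to $G\otimes f^*K[-r]$. This is an iterated extension of objects $G(-j)[j-r]$ with $0\le j\le r$. Its $\sigma$-phases are thus at most $\phi$, and by assumption so are its $\sigma'$-phases. Hence $\psi+i\le\phi$ and $i<0$. This proves \eqref{one}. The same inequality holds with $\sigma$ and $\sigma'$ exchanged.

We finish by a variant of the argument of \cite[Lemma 6.4]{B2}; compare \cite{FLZ}. Let $G\in\cN_W$ and $\phi=\phi^+_\sigma(G)$. Let $A\to G\to B$ be the $\sigma'$-truncation triangle at $\phi$, and suppose that $A\ne0$. By \eqref{one} we have $A\in\cP'(\phi,\phi+1]$ and $B[-1]\in\cP(\le\phi)$. The second inclusion gives $A\in\cP(\le\phi)$.

Let $C\in\cN_W$ be the last Harder--Narasimhan factor of $A$ for $\sigma$. Since $\Hom(A,C)\ne0$, we have $\phi<\phi^+_{\sigma'}(C)\le\phi_\sigma(C)+1$. Thus
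\[
A\in\cP(\phi-1,\phi]\cap\cP'(\phi,\phi+1].
\]
This places $Z(A)$ in two disjoint half-planes, which is absurd. So $\phi^+_{\sigma'}\le\phi^+_\sigma$ on $\cN_W$, and equality follows by symmetry.
\end{proof}

\section{Increasing the volume of the base}\label{volume}

\subsection{Fine stability conditions}

\begin{definition}
Let $0<\eps\le1/10$. We say that $\sigma$ is \textbf{$\eps$-fine} for $L$ if $d(\sigma,\sigma\otimes L)\le1/2$ and
\begin{equation}\label{fine}
\|Z\ell^k\|_\sigma\le\eps^k\qquad\text{for all }k\ge1.
\end{equation}
\end{definition}

\begin{lemma}\label{small}
If $\sigma$ is $\eps$-fine, then the path $Ze^{-b\ell}$, $0\le b\le1$, lifts to a path of speed at most $2\eps$ from $\sigma$ to $\sigma\otimes L$. In particular,
\[
d(\sigma,\sigma\otimes L)\le\eps\qquad\text{and}\qquad m(G(\pm1))\le e^{2\eps}m(G).
\]
If \eqref{fine} holds along a path, with $\eps\le1/10$ possibly varying, and one member of the path is fine, then all its members are fine.
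\end{lemma}

\begin{proof}
We have $\|Z\ell e^{-b\ell}\|_\sigma\le\eps e^\eps$, so Lemma \ref{paths}(3) gives a lift of speed at most $2\eps$. Its endpoint has the same central charge as $\sigma\otimes L$ and lies at distance at most $\eps+1/2$ from it. Hence the two coincide. For the last claim, the continuous function $d(\sigma_u,\sigma_u\otimes L)$ takes no value in $(1/10,1/2]$.
\end{proof}

Set
\[
\kappa=12n^2,\qquad\eps_0=\frac{1}{10\kappa^2},\qquad Z^t=Ze^{-it\ell}.
\]

\begin{proposition}\label{flow}
Let $\sigma$ be $\eps_0$-fine. Then the path $Z^t$, $t\ge0$, lifts to a path $\sigma^t$ starting at $\sigma$. The stability condition $\sigma^t$ is $\eps(t)$-fine, where $\eps(t)=\kappa/(t+\eps_0^{-1})$, and
\begin{equation}\label{monotone}
m_u(G)\le2m_t(G)\qquad\text{for all $G$ and all $0\le u\le t$}.
\end{equation}
The restrictions of $\sigma^t$ to the categories $\cD_\Sigma$ do not depend on $t$.
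\end{proposition}

\begin{proof}
Put $R=\eps_0^{-1}$. Suppose that the lift exists and satisfies \eqref{monotone} for $t\le T$, and fix such a $t$.

For an object $G$, the function $P(u)=Z^u(G)$ is a polynomial of degree at most $n$. On $[0,t]$ we have $|P|\le2m_t(G)$. On $[-R,0]$, condition \eqref{fine} for $\sigma$ gives $|P|\le e\,m_0(G)\le6m_t(G)$. Markov's inequality says that on an interval of length $\lambda$ one has $\max|P'|\le2n^2\lambda^{-1}\max|P|$. Applying it $k$ times we obtain
\[
|Z^t(\ell^k G)|=|P^{(k)}(t)|\le6\Big(\frac{2n^2}{t+R}\Big)^km_t(G)\le\eps(t)^k\,m_t(G).
\]
By Lemma \ref{small}, $\sigma^t$ is $\eps(t)$-fine. In particular, the speed of the lift is at most $\eps(t)$.

Let $G$ be $\sigma^t$-stable of phase $\phi$. By Lemma \ref{bayer} the phases of $G(1)$ lie in $[\phi,\phi+1/2]$, so $\mathrm{Im}\,\big(Z^t(G(1))/Z^t(G)\big)\ge0$. Expanding $[L]=e^\ell$ we get
\[
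\mathrm{Re}\,\frac{\dot Z^t(G)}{Z^t(G)}=\mathrm{Im}\,\frac{Z^t(\ell G)}{Z^t(G)}\ge-\sum_{k\ge2}\frac{\eps(t)^k}{k!}\ge-\eps(t)^2.
\]
By Lemma \ref{paths}(1), the bound $\frac{d}{dt}\log m_t(G)\ge-\eps(t)^2$ follows for every $G\ne0$. As $\int_0^\infty\eps(t)^2dt=1/10$, inequality \eqref{monotone} holds for $t\le T$ with $e^{1/10}$ in place of $2$.

Thus the set of admissible $T$ is open in $[0,\infty)$. It is closed by Lemma \ref{paths}(2), so the lift exists for all $t$. The last assertion holds because $Z^t=Z$ on $\cD_\Sigma$.
\end{proof}

\subsection{A uniform bound for tensor products}

\begin{proposition}\label{distortion}
If $\sigma$ is $\eps_0$-fine and bounded, then $\sup_{t\ge0}\delta_A(\sigma^t)<\infty$ for every $A\in\Db(X)$.
\end{proposition}

\begin{proof}
Put $\Psi(t)=\sup_{u\le t}\log^+\delta_A(\sigma^u)$. The speed of $\sigma^u$ is at most $\kappa/(u+1)$, so
\begin{equation}\label{growth}
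\Psi(t)\le\Psi(0)+2\kappa\log(1+t).
\end{equation}

By Lemma \ref{small}, the path $\sigma^u$ extends to a continuous family $\sigma_\zeta$ over the half-plane $\zeta=b+iu$, $u\ge0$. It has central charges $Ze^{-\zeta\ell}$, so it is holomorphic, and it satisfies $\sigma_{iu}=\sigma^u$ and $\sigma_{\zeta+1}=\sigma_\zeta\otimes L$. If $j=\lfloor b\rfloor$, then $m_{\sigma_\zeta}(G)$ is within a factor $2$ of $m_u(G(-j))$. Hence $\delta_A(\sigma_\zeta)\le4\delta_A(\sigma^u)$.

Let $t\ge1$, and let $\zeta$ lie in the square $|b|\le t$, $0\le u\le2t$. Using in turn \eqref{monotone}, the bound on the speed, and Lemma \ref{small}, we get
\[
m_{\sigma_\zeta}(G)\le4m_{2t}(G(-j))\le2^{\kappa+2}m_t(G(-j))\le2^{\kappa+2}e^{4\kappa}m_t(G).
\]
So on this square
\[
m_{\sigma_\zeta}(G\otimes A)\le C\,\delta_A(\sigma^u)\,m_t(G),
\]
where $C$ depends only on $n$.

If $G\otimes A\ne0$, the logarithm of the left-hand side is subharmonic in $\zeta$. Each side of the square has harmonic measure $1/4$ at the centre $it$. Therefore
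\[
\log\delta_A(\sigma^t)\le\log C+\tfrac14\Psi(0)+\tfrac34\Psi(2t).
\]
It follows that $\Psi(t)\le C'+\frac34\Psi(2t)$ for all $t\ge1$, with $C'$ independent of $t$. Iteration gives $\Psi(t)\le4C'+(3/4)^N\Psi(2^Nt)$. By \eqref{growth} the last term tends to zero as $N\to\infty$.
\end{proof}

\section{Localization}\label{local}

From now on $f$ is an isomorphism over the complement of a nonempty finite set $\Sigma$, as in the Introduction.

\begin{proposition}\label{localization}
Let $\sigma_\nu=(Z_\nu,\cP_\nu)$, $\nu\ge1$, be $\eps_\nu$-fine, with $\eps_\nu\to0$. Assume that $\sup_\nu\delta_A(\sigma_\nu)<\infty$ for every $A$. Then for every $\beta\in\Lambda_\CC$ of rank zero
\[
\limsup_\nu\|Z_\nu\beta\|_{\sigma_\nu}=\limsup_\nu\|Z_\nu\beta\|_{\sigma_\nu|_\Sigma}.
\]
\end{proposition}

\begin{proof}
Write $\xi_\nu=Z_\nu\beta$ and denote the right-hand side by $c_0$. It is clearly at most the left-hand side.

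Call a homogeneous ideal $I\subset\mathrm{Sym}\,V$ \emph{bad} if there is $c>c_0$ with the following property: for infinitely many $\nu$ there is a $\sigma_\nu$-stable object $G_\nu$, killed by all forms in $I$, such that
\[
|\xi_\nu(G_\nu)|\ge c\,m_\nu(G_\nu).
\]
If the proposition fails, the zero ideal is bad. Choose a maximal bad ideal $I$, together with $c$ and the objects $G_\nu$. By the definition of $c_0$, the objects $G_\nu$ do not lie in $\cD_\Sigma$ for large $\nu$. So $I$ vanishes at some point $p\in S\setminus\Sigma$.

\smallskip
\emph{Step 1: the choice of a form.} The fibre over $p$ is a single point $x$. A class of rank zero in $K_0(X)$ vanishes on a neighbourhood of $x$. By the localization sequence we can therefore write $\beta=\sum c_i[A_i]$, where the $A_i$ are coherent sheaves whose supports miss $x$. Their images in $S$ miss $p$. So there is a form $s$ of some degree $q\ge1$ that kills all $A_i$ and satisfies $s(p)\ne0$.

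Since $A_i$ is a direct summand of $A_i\otimes K_s$, for every object $F$ we have
\begin{equation}\label{divisor}
|\xi_\nu(F)|\le\sum|c_i|\,m_\nu(F\otimes K_s\otimes A_i)\le C\,m_\nu(F\otimes K_s),
\end{equation}
with $C$ independent of $F$ and $\nu$. Fix $k\ge1$ with $4C/k<(c-c_0)/2$. We will show that $I+(s^k)$ is bad. This contradicts maximality, because $s(p)\ne0$.

\smallskip
\emph{Step 2: a part on which $s$ is almost invertible.} We drop the index $\nu$, and write $o(1)$ for quantities tending to zero as $\nu\to\infty$. After rotating and rescaling $\sigma$, we may assume that $G$ has phase $0$ and $Z(G)=1$.

We work in the abelian category $\cA=\cP(-1/2,1/2]$, on which $\mu=\mathrm{Re}\,Z$ is additive and nonnegative. Put $\eta=(k+1)q\eps_\nu$, and take $\nu$ so large that $\eta<1/6$. For $F\in\cP[-\eta,0]$ we have
\begin{equation}\label{thin}
|\mathrm{Im}\,Z(F)|\le\tan(\pi\eta)\,\mu(F),\qquad m(F)\le2\mu(F).
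\end{equation}

For $0\le j\le k$, Lemmas \ref{bayer} and \ref{small} give $G(-jq)\in\cP[-kq\eps_\nu,0]$. Let $N_j$ be the image in $\cA$ of $s^j\colon G(-jq)\to G$. It is a quotient of the source and a subobject of the target, so it also lies in $\cP[-kq\eps_\nu,0]$. Hence $N_j$ and $N_j(-q)$ lie in $\cP[-\eta,0]$. The $N_j$ decrease and $\mu(N_0)=1$, so for some $j<k$
\[
\mu(N_j)-\mu(N_{j+1})\le1/k.
\]

Consider the morphism $s\colon N_j(-q)\to N_j$ in $\cA$. Its image $J$ lies in $\cP[-\eta,0]$. It contains $N_{j+1}$, since the composition
\[
G(-jq-q)\longrightarrow N_j(-q)\xrightarrow{\ s\ }N_j\longrightarrow G
\]
is $s^{j+1}$. Also $Z(N_j(-q))=Z(N_j)+o(1)$ by \eqref{fine} and \eqref{thin}. Applying \eqref{thin} to $N_j$ and $J$, we see that the kernel and the cokernel of this morphism both satisfy $|Z|\le1/k+o(1)$.

The phases of the kernel lie in $(-1/2,0]$, and those of the cokernel lie in $[-\eta,1/2]$. Both intervals have length at most $2/3$, so for both objects $m\le2|Z|$. The cone of the morphism is $N_j\otimes K_s$. We conclude that $m(N_j\otimes K_s)\le4/k+o(1)$, and \eqref{divisor} gives
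\[
|\xi(N_j)|\le4C/k+o(1).
\]

\smallskip
\emph{Step 3: the remaining part.} Let $Q=G/N_j$. Its phases lie in $[0,1/2]$, so
\[
m(Q)\le\mu(Q)+\mathrm{Im}\,Z(Q)\le1+o(1).
\]
On the other hand, $|\xi(Q)|\ge c-4C/k-o(1)$. Put $c'=(c+c_0)/2$. For large $\nu$ we get $Q\ne0$ and $|\xi(Q)|\ge c'm(Q)$. The same inequality then holds for some stable factor $Q'$ of $Q$.

Now $Q=(G\otimes K_{s^j})_{\le1/2}$, and $G\otimes K_{s^j}$ is killed by $I$ and by $s^k$. For large $\nu$, Lemma \ref{kill} applies to a fixed finite set of generators of $I+(s^k)$, and shows that they kill $Q'$. So $I+(s^k)$ is bad, with the constant $c'>c_0$.
\end{proof}

\section{Existence}\label{existence}

\subsection{A starting point}
Let $H$ be a very ample line bundle on $X$. By Lemma \ref{li}, Li's construction provides normalized stability conditions $\sigma_H\in\Stab^\dagger(X)$ that are bounded and $\eps_0$-fine for $H$, and for which all $\cO_x$ are stable of phase $1$.

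The results above apply to the identity morphism of $X$ and the line bundle $H$. We denote by $\sigma_{H,t}=(Z_{H,t},\cP_{H,t})$ the path obtained from $\sigma_H$ by Proposition \ref{flow} in this setting. All $\cO_x$ remain stable of phase $1$ along it.

\begin{lemma}\label{start}
For $t\gg0$ the stability condition $\sigma_{H,t}$ is $\eps_0$-fine for $L$. In particular, it restricts to $\cD_\Sigma$.
\end{lemma}

\begin{proof}
A class $\beta$ of rank zero satisfies $\beta\cdot[\cO_x]=0$. So Propositions \ref{distortion} and \ref{localization}, applied to the identity morphism and $H$, give
\[
\|Z_{H,t}\beta\|_{\sigma_{H,t}}\to0\qquad\text{as }t\to\infty.
\]
Taking $\beta=\ell^k$ we obtain \eqref{fine} for large $t$.

By Lemma \ref{paths}(3), the path $Z_{H,t}e^{-b\ell}$, $0\le b\le1$, has a lift whose speed tends to zero. For large $t$ this lift consists of stability conditions adapted to $H$, and their restrictions to objects supported at a point are constant. Let $\sigma'$ be its endpoint. Then $\sigma'$ and $\sigma_{H,t}\otimes L$ satisfy the assumptions of Proposition \ref{unique} for $H$, so they are equal. Therefore $d(\sigma_{H,t},\sigma_{H,t}\otimes L)\to0$.
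\end{proof}

The stability conditions $\sigma_{H,t}$ that are $\eps_0$-fine for $L$, for all choices of $H$ and $\sigma_H$, are the ones whose restrictions define $\Stab^\dagger(X/S)$.

\subsection{Lifting paths}

\begin{proposition}\label{lifting}
Let $\sigma=(Z_0,\cP)$ be normalized, bounded and $\eps_0$-fine for $L$. Let $\tau_u$, $0\le u\le1$, be a smooth path in $\Stab(X/S)$ with $\tau_0=\sigma|_\Sigma$. Let $Z_u$ be a smooth path in $\Hom(\Lambda,\CC)$ that starts at $Z_0$ and extends the central charges of $\tau_u$.

Then for $t\gg0$ the path $u\mapsto Z_u^t$ lifts to a path $\sigma_u^t$ starting at $\sigma^t$, and $\sigma^t_u|_\Sigma=\tau_u$. Moreover, $\sigma_u^t$ is $O(1/t)$-fine and each $\delta_A(\sigma^t_u)$ is bounded, uniformly in $u$ and $t$.
\end{proposition}

\begin{proof}
All $Z_u$ are normalized. So we can write $Z_u=Z_0a_u$ and $\dot Z_u=Z_u\beta_u$, where $\beta_u$ has rank zero. Let $c_0$ be the maximal speed of $\tau_u$, and put $c=c_0+1$.

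Let $u(t)\in[0,1]$ be maximal such that the lift exists on $[0,u(t)]$ and has speed at most $c$ on $[0,u(t))$. The maximum exists by Lemma \ref{paths}(2). For $u\le u(t)$, the masses for $\sigma_u^t$ and $\sigma^t$ differ by a factor of at most $e^c$. By Proposition \ref{distortion}, each $\delta_A(\sigma^t_u)$ is therefore uniformly bounded. By \eqref{mult} and Proposition \ref{flow},
\[
\|Z_u^t\ell^k\|_{\sigma_u^t}\le e^c\,\|Z_0^t\ell^ka_u\|_{\sigma^t}=O(t^{-k}).
\]
By Lemma \ref{small}, for large $t$ all these $\sigma_u^t$ are $O(1/t)$-fine. Their restrictions to $\cD_\Sigma$ start at $\tau_0$ and have the same central charges as $\tau_u$, so $\sigma^t_u|_\Sigma=\tau_u$.

It remains to prove that $u(t)=1$ for large $t$. Otherwise there is a sequence $t_\nu\to\infty$ such that the numbers $u_\nu=u(t_\nu)<1$ converge to some $u_*$. Put $\sigma_\nu=\sigma^{t_\nu}_{u_\nu}$. By maximality of $u_\nu$,
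\[
\|Z^{t_\nu}_{u_\nu}\beta_{u_\nu}\|_{\sigma_\nu}\ge c.
\]
By \eqref{mult}, replacing $\beta_{u_\nu}$ with $\beta_{u_*}$ changes the left-hand side by $o(1)$. Proposition \ref{localization} now gives
\[
c\le\limsup_\nu\|Z_{u_\nu}\beta_{u_*}\|_{\tau_{u_\nu}}=\|\dot Z_{u_*}\|_{\tau_{u_*}}\le c_0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (3) determines the restriction of $\sigma$ to every $\cD_p$, so uniqueness follows from Proposition \ref{unique}.

For existence, join $\tau$ by a smooth path in $\Stab(X/S)$ to the restriction of one of the stability conditions of Lemma \ref{start}. Extend its central charges to a smooth path $Z_u$ from the central charge of that stability condition to $Z$. Proposition \ref{lifting} gives $\sigma_1^t\in\Stab^\dagger(X)$, which satisfies (1) and (2) and restricts to $\tau$. For $p\notin\Sigma$ the central charge on $\cD_p$ never changes during the construction, so neither does the restriction to $\cD_p$. Together with Lemma \ref{restrict} this proves (3).

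We next check local uniformity. By \eqref{mult} and Lemma \ref{paths}(3), there is a ball around $0$ in the space of classes $\beta$ of rank zero, independent of $t$, for which the paths $Z^te^{u\beta}$, $0\le u\le1$, lift from $\sigma^t_1$ with speed at most $1$. As in the proof of Proposition \ref{lifting}, the lifts are uniformly $O(1/t)$-fine. For large $t$ their restrictions to $\cD_\Sigma$ are thus the lifts of $Ze^{u\beta}$ from $\tau$, and their restrictions to the other $\cD_p$ are constant. As $\beta$ varies, this solves the extension problem on a fixed neighbourhood of $(\tau,Z)$.

Finally, any normalized stability condition close to $\sigma(\tau,Z,t)$ satisfies (2), and satisfies (3) for its own restriction to $\cD_\Sigma$. By uniqueness, $\sigma(\tau,Z,t)$ is therefore locally the lift of $Z^t$ under the local isomorphism $\Stab(X)\to\Hom(\Lambda,\CC)$. This gives continuity and holomorphy.
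\end{proof}

\begin{proof}[Proof of Corollary \ref{embedding}]
Choose a linear section of the restriction map on central charges. It gives an extension $Z(\tau)$ that is holomorphic in $\tau$. By local uniformity there is a continuous function $t(\tau)$ for which $\sigma(\tau,Z(\tau),t(\tau))$ is defined. It can be chosen constant on a given relatively compact open subset.
\end{proof}

\begin{corollary}\label{equivalence}
Let $f'\colon X'\to S$ be a second morphism from a smooth projective variety that is an isomorphism over $S\setminus\Sigma$. Let $\Phi\colon\Db(X)\to\Db(X')$ be an equivalence that commutes with tensoring by $\cO_S(1)$ and identifies the corresponding skyscraper sheaves over $S\setminus\Sigma$. If $\tau\in\Stab^\dagger(X/S)$ and $\Phi\tau\in\Stab^\dagger(X'/S)$, then
\[
\Phi\,\sigma(\tau,Z,t)=\sigma(\Phi\tau,Z\circ\Phi^{-1},t)\qquad\text{for }t\gg0.
\]
In particular, if one such $\tau$ exists, then $\Phi(\Stab^\dagger(X))=\Stab^\dagger(X')$.
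\end{corollary}

\begin{proof}
The categories $\cD_\Sigma$ for $X$ and $X'$ are the orthogonals to these skyscraper sheaves, so $\Phi$ identifies them. Both sides of the formula satisfy conditions (1)--(3) of Theorem \ref{main} on $X'$.
\end{proof}

\section{Threefolds}\label{threefolds}

\subsection{The local projective plane}
Let $\cD_0$ be the bounded derived category of coherent sheaves on the total space of $\cO_{\PP^2}(-3)$ supported on the zero section. We use two results of Bayer and Macr\`i \cite{BM}.
\begin{itemize}
\item The normalized stability conditions on $\cD_0$ for which all skyscraper sheaves are stable of phase $1$ form a connected set $U$; see the description of the geometric chamber in \cite[Sections 2--4]{BM}.
\item The universal cover of the moduli stack of elliptic curves with $\Gamma_1(3)$-structure embeds into the space of normalized stability conditions on $\cD_0$, with central charges solving the Picard--Fuchs equation. The image meets $U$. It is preserved by the group $\Gamma_1(3)$ generated by $-\otimes\cO(1)$ and the twist in $\cO_{\PP^2}$; see \cite[Sections 8--9]{BM}.
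\end{itemize}

\begin{proof}[Proof of Corollary \ref{plane}]
The groups $\mathrm H^1(\PP^2,T_{\PP^2}(3k))$ and $\mathrm H^1(\PP^2,\cO(3k))$ vanish for $k\ge1$. By Grauert's criterion, the formal neighbourhood of $E$ is isomorphic to that of the zero section. Hence $\cD_\Sigma\simeq\cD_0$ by \cite{O}. The classes of a point, a line and $E$ are independent in $\Lambda$, so $K_0(\cD_0)=\mathbb{Z}^3$ embeds into $\Lambda$.

The restrictions from Lemma \ref{start} lie in $U$. Therefore $\Stab^\dagger(X/S)$ is the component containing $U$, and it contains the Bayer--Macr\`i family. The first assertion follows from Corollary \ref{embedding}.

The twist in $\cO_E(k)$ commutes with tensoring by $L$, fixes $\cO_x$ for $x\notin E$, and acts on $\cD_0$ as an element of $\Gamma_1(3)$. So Corollary \ref{equivalence} applies to it.
\end{proof}

\subsection{Flops}
Let $f\colon X\to S$ be a flopping contraction of a threefold, of relative Picard number one, and let $E$ be its exceptional locus. The image of $K_0(\cD_\Sigma)$ in $\Lambda$ has rank two, with coordinates $\chi$ and $\deg_H$.

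Call $\tau\in\Stab(X/S)$ \textbf{standard} if $\cP_\tau(0,1]$ is the category $\Coh_E(X)$ of sheaves supported on $E$. The standard stability conditions have central charges $-\chi+w\deg_H$ with $\mathrm{Im}\,w>0$, and they form a connected set.

\begin{lemma}\label{standard}
The restrictions from Lemma \ref{start} are standard.
\end{lemma}

\begin{proof}
It suffices to show that a stable object $G\in\cD_\Sigma$ of phase $\phi\in(0,1]$ is a sheaf. Assume that it is not. Comparison with the stable objects $\cO_x$ shows that $\cH^i(G)=0$ for $i>0$, and also for $i=0$ if $\phi=1$. It shows as well that the lowest cohomology sheaf $\cH^{-j}(G)$, where $j\ge1$, is pure of dimension one.

For a general section $s$ of $H$, the object $G\otimes K_s$ has finite support and nonzero cohomology in degree $-j$. By Lemma \ref{bayer} for $H$,
\[
1+j\le\phi^+(G\otimes K_s)\le\phi+1.
\]
Thus $\phi=j=1$, and $G=F[1]$ for a one-dimensional sheaf $F\in\cP(0)$.

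Now $F\otimes H$ lies in $\cP[0,1)$, and its central charge $Z(F)-\deg_HF$ is real. So it lies in $\cP(0)$. By induction $F\otimes H^k\in\cP(0)$ for all $k\ge0$. This is impossible, since its central charge is negative for large $k$.
\end{proof}

We recall the facts that we need from \cite{B1,V}. The flop equivalence $\Phi\colon\Db(X)\to\Db(X^+)$ is linear over $S$, is the identity over $S\setminus\Sigma$, and takes the perverse heart ${}^{-1}\mathrm{Per}(X/S)$ to ${}^0\mathrm{Per}(X^+/S)$. Both hearts are tilts of the categories of sheaves, for torsion pairs whose torsion parts contain the skyscraper sheaves.

The heart $\cA={}^{-1}\mathrm{Per}(X/S)\cap\cD_\Sigma$ has finite length. Its simple objects are the structure sheaves of the fibres over $\Sigma$, which have $\chi=1$, and the objects $\cO_C(-1)[1]$ for the components $C\simeq\PP^1$ of $E$. The local wall-crossing in the next proof is the one described in \cite{B3,T1}.

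\begin{proof}[Proof of Corollary \ref{flop}]
For small $b>0$ the functional $-\chi+b\deg_H$ is negative on the simple objects of $\cA$. It thus defines $\tau_0\in\Stab(X/S)$ with $\cP(1)=\cA$. Deform it to $\tau_\eta$, with central charge $-\chi+(b+i\eta)\deg_H$. For small $|\eta|$ we have $\cP_{\tau_\eta}(1/2,3/2]=\cA$.

Every $G\in\cA$ fits into an exact sequence
\[
0\to\cH^{-1}(G)[1]\to G\to\cH^0(G)\to0
\]
in $\cA$. If $\eta>0$, the first term has phase greater than $1$ and the last has phase at most $1$, when they are nonzero. So one of them vanishes if $G$ is semistable. It follows that $\cP_{\tau_\eta}(0,1]\subset\Coh_E(X)$, and $\tau_\eta$ is standard.

The functional $\deg_H\circ\,\Phi^{-1}$ vanishes on points, so it is a nonzero multiple of the degree on the contracted curves of $X^+$. The same argument shows that $\Phi\tau_\eta$ is standard for one of the two signs of $\eta$. If this sign were positive, $\Phi$ would send all skyscraper sheaves to skyscraper sheaves, and the flop would be an isomorphism by \cite[Corollary 5.23]{H}. So the sign is negative.

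By Lemma \ref{standard}, for small $\eta<0$ we have $\tau_\eta\in\Stab^\dagger(X/S)$ and $\Phi\tau_\eta\in\Stab^\dagger(X^+/S)$. It remains to apply Corollary \ref{equivalence}.
\end{proof}

\appendix
\section{Li's stability conditions}\label{appendix}

We recall the construction of \cite[Sections 5 and 6]{Li}. Let $C$ be an elliptic curve, and let $\Theta$ be the sum of the pullbacks to $C^N$ of the class of a point. For rational $a>0$ and $b$ there is a stability condition $\sigma^{a,b}$ on $C^N$ with central charge
\[
Z^{a,b}=-\int e^{-(b+ia)\Theta}\,\mathrm{ch},
\]
for which the skyscraper sheaves are stable of phase $1$. These stability conditions have the following properties.
\begin{itemize}
\item They satisfy the support property for a lattice through which all $\int\Theta^k\,\mathrm{ch}$ factor.
\item $d(\sigma^{1,0},\sigma^{1,b})\to0$ as $b\to0$.
\item Tensoring with a line bundle of class $\Theta$ sends $\sigma^{a,b}$ to $\sigma^{a,b+1}$.
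\item If $[r]$ denotes multiplication by $r$, then $\sigma^{r^2a,r^2b}$ is induced from $\sigma^{a,b}$ by the functor $[r]_*$. Here \emph{induced} means that semistability, phases and central charges are computed after applying the functor.
\end{itemize}

Let $\iota\colon X\hookrightarrow\PP^N$ be the embedding given by $H$, and let
\[
\pi\colon C^N\to(\PP^1)^N\to\PP^N
\]
be the quotient by sign changes and permutations. Then $\pi^*\cO(1)$ has class $2\Theta$. Li proves that for $a\gg0$ the functor $\pi^*\iota_*$ induces a stability condition on $X$ from $\sigma^{a,0}$. For $a\gg0$ these lie in the component $\Stab^\dagger(X)$, which does not depend on $H$; see \cite{LLL,C}.

\begin{lemma}\label{li}
Let $\sigma_H$ be the stability condition on $X$ induced from $\sigma^{r^2,0}$, rescaled so as to be normalized. For $r\gg0$ it is bounded and $\eps_0$-fine for $H$, and all $\cO_x$ are stable of phase $1$.
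\end{lemma}

\begin{proof}
Up to scale, $\sigma_H$ is induced from $\sigma^{1,0}$ by the functor $F_r=[r]_*\pi^*\iota_*$. Put $h=\log[H]$. Since $[r]^*\Theta=r^2\Theta$, with the same scale we have
\[
Z(h^kG)=(2/r^2)^k\,Z^{1,0}(\Theta^k\cdot F_rG).
\]
The support property of $\sigma^{1,0}$ gives $\|Zh^k\|_{\sigma_H}=O(r^{-2k})$. Furthermore,
\[
d(\sigma_H,\sigma_H\otimes H)\le d(\sigma^{r^2,0},\sigma^{r^2,2})\le d(\sigma^{1,0},\sigma^{1,2/r^2})\longrightarrow0.
\]
So $\sigma_H$ is $\eps_0$-fine for large $r$.

If $G$ is semistable, the phases of $G\otimes H^{\pm1}$ are within $1/4$ of the phase of $G$. Hence
\[
m(G\otimes H^{\pm1})\le\sqrt2\,|Z(G\otimes H^{\pm1})|\le2m(G).
\]
By subadditivity of the mass, the objects $A$ with $\delta_A(\sigma_H)<\infty$ form a thick subcategory containing all powers of $H$. These generate $\Db(X)$, so $\sigma_H$ is bounded. By \eqref{mult}, this also recovers the support property with respect to $\Lambda$, proved in \cite{C}.

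Finally, $\pi^*\iota_*\cO_x$ is a sheaf of finite length, so $\cO_x$ is semistable of phase $1$. It is simple among the sheaves supported at $x$, hence stable by Lemma \ref{restrict}.
\end{proof}

\end{document}
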